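# Ihara's lemma in higher dimension at every non-Eisenstein ideal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clozel, Harris and Taylor conjectured a generalization of Ihara's lemma to definite unitary groups. For the similitude groups which uniformize the supersingular locus of a Kottwitz–Harris–Taylor Shimura variety, Boyer proved it under a restriction on $l$ and two multiplicity one hypotheses. We prove it for these groups assuming only that the residual Galois representation is irreducible. We also obtain a level raising statement.

## Introduction

Let $F=F^+E$ be a CM field, with $E$ imaginary quadratic and complex conjugation $c$. Let $\overline B$ be a central division algebra over $F$ of dimension $d^2\ge4$ with an involution of the second kind, and let $\overline G/\mathbb Q$ be an associated similitude group. We keep the standing assumptions of Boyer [Bo1, Introduction and §1.1]:

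- the unitary group is compact at infinity and quasi-split at the primes not split in $E$;
- each $\overline B_x$ is split or a division algebra;
- $\overline B$ has invariant $1/d$ at a place $v_0$, lying over a prime $p_0$ split in $E$;
- the algebra $B$ which is split at $v_0,v_0^c$ and agrees with $\overline B$ elsewhere is a division algebra.

Fix a prime $l\ne p_0$. A maximal ideal $\mathfrak m$ of the unramified Hecke algebra outside a finite set $S$, occurring in automorphic forms on $\overline G$, defines a representation $\overline\rho_{\mathfrak m}:G_F\to GL_d(\overline{\mathbb F}_l)$. Let $w_0\nmid l$ be a place of $F$, over a prime split in $E$, at which $\overline B$ is split. For a level $\overline U^{w_0}$ away from $w_0$, put
$$\mathcal S=\mathcal C^\infty\bigl(\overline G(\mathbb Q)\backslash\overline G(\mathbb A^\infty)/\overline U^{w_0},\overline{\mathbb F}_l\bigr).$$

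**Conjecture** ([CHT, Conjecture B], as formulated in [Bo1]). *If $w_0\notin S$ and $\overline\rho_{\mathfrak m}$ is irreducible, then every irreducible $GL_d(F_{w_0})$-subrepresentation of $\mathcal S_{\mathfrak m}$ is generic.*

**Theorem.** *The conjecture is true. More generally, its conclusion holds whenever $\overline\rho_{\mathfrak m}$ is irreducible and at most tamely ramified at $w_0$.*

*Remark.* The main theorem of [Bo1] has three further hypotheses: (H1) $l\ge d+1$, with finitely many exceptions; (H2) $\overline\rho_{\mathfrak m}$ is multiplicity free at $w_0$ and contains no full Zelevinsky line; (H3) it is multiplicity free at $v_0$. Thorne [Th] treated some banal places of Steinberg type. Boyer [Bo3] later treated $q_{w_0}\equiv1\bmod l$, assuming among other things that $l>2(d+1)$, that $\zeta_l\notin F$, that $\overline\rho_{\mathfrak m}$ is irreducible over $F(\zeta_l)$, and that it has a potentially diagonalizable automorphic lift. Yang [Ya] treated banal $l$, regular semisimple Frobenius, $F_{w_0}\ne\mathbb Q_p$ unramified, and cohomologically generic $\mathfrak m$. The theorem above allows $l=2$, any irreducible image, any $q_{w_0}$ and Frobenius, and any behaviour at $l$ and at the ramified places of $\overline B$.

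*Remark.* The groups of [CHT] and [Ya] need not have a place such as $v_0$. We use that place in §2.4, and make no claim about groups outside the setting above.

The proof compares automorphic forms with the ring $R$ of tame parameters at $w_0$. The main point is that their Whittaker vectors form an $R$-module of finite projective dimension. On the Whittaker part of the cohomology of the Shimura variety, the Hodge–Tate period map trivializes the Hodge bundle. Galois conjugation of this trivialization gives a cocycle, and the reciprocity law applied to this cocycle kills the Eisenbud operators of $R$. Ihara's lemma then follows from the self-duality of the Emerton–Helm family [EH], which we prove using function fields.

The cocycle is a variant of Flach's classes [Fl], whose relation with derivations of Hecke algebras is due to Mazur and Weston [We]. Deducing Ihara's lemma from flatness over a local deformation ring is an idea of Manning and Shotton [MS]. Its relation with the Emerton–Helm family was studied by Sorensen [So]. The passage through $v_0$ comes from [Bo1], and Igusa stacks were applied to this problem in [Ya].

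**Proposition.** *In the situation of the conjecture, with $\mathcal S_{\mathfrak m}\neq0$, let $\tau$ be any lift of $\overline\rho_{\mathfrak m}|_{G_{F_{w_0}}}$ to $\overline{\mathbb Z}_l$. There is an automorphic representation of $\overline G$, of some weight and congruent to $\mathfrak m$, whose Galois representation is isomorphic to $\tau$ on inertia at $w_0$, over $\overline{\mathbb Q}_l$. It is unramified outside $S$, $l$, $w_0$ and one auxiliary place. The auxiliary place is not needed if $\overline\rho_{\mathfrak m}\not\simeq\overline\rho_{\mathfrak m}(1)$.*

Under (H2) this raises the level along all Zelevinsky segments at once, whereas [Bo1] treats one segment at a time.

## 1. Shimura varieties and local families

Let $L/\mathbb Q_l$ be a finite extension, enlarged when necessary, with integers $\mathcal O$, uniformizer $\lambda$ and residue field $k$. Frobenius elements $\mathrm{Frob}_x$ are geometric.

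### 1.1. Geometry

We refer to [HT, Ch. III] and [Bo1, §1.1]. Let $G$ be the similitude group attached to $B$ which has signature $(1,d-1)\times(0,d)\times\dots\times(0,d)$ and agrees with $\overline G$ at the finite places away from $v_0$. Its Shimura varieties $X_K$ are smooth and projective of dimension $d-1$ over $F$. They carry an abelian scheme $\mathcal A$.

Call a place $v$ of $F$ *split* if the prime $p$ below it is not $l$, splits in $E$, and $B_v$ is split. With $u=v|_E$ we have $G(\mathbb Q_p)=\mathbb Q_p^\times\times\prod_{w\mid u}(B_w^{op})^\times$. We embed $G_v=GL_d(F_v)$ with multiplier $N_{F_v/\mathbb Q_p}\circ\det$. Then $G(\mathbb A^\infty)=G_v\times G^v$, and over $F_v$ the Hodge cocharacter factors through $G_v$. Over $\mathcal O_v$ we have $\mathcal A[v^\infty]=\mathcal G^d$, with $\mathcal G$ of dimension $1$ and $\mathcal O_v$-height $d$. The rest of $\mathcal A[u^\infty]$ is étale.

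Let $\mathrm{Lie}^+\mathcal A$ be the part of the Lie algebra on which $E$ acts through the structure map. Over $\overline F$ it is the tensor product of the simple $B\otimes_F\overline F$-module with a $G(\mathbb A^\infty)$-equivariant line bundle. At each split place this line bundle is $\mathrm{Lie}\,\mathcal G$. Let
$$\mathcal X\longrightarrow X_{\overline F}$$
be the associated $\mathbb G_m$-torsor. Every element of $G_F$ lifts to an equivariant automorphism of $\mathcal X$, canonically up to a scalar in $\overline F^\times$.

Enlarge $S$ to the set of all places over finitely many primes, including $l$, $p_0$, and those where $F$, $B$ or the level is ramified. A place $w\notin S$ of degree one over a prime $p$ is called *good*.

**Notation 1.1.1.** For $w$ good and $u=w|_E$, consider the isogenies of multiplier $p$ whose kernel meets $\mathcal A[u^\infty]$ in $C^d$, with $C\subset\mathcal G[p]$ of order $p$. Let $T_w$ be the Hecke operator summing the pullbacks along them. Put $\nu_w=p^{d-1}\langle p\rangle$, where $\langle p\rangle$ is pullback along the isogeny $p$. Let $\mathbb T$ be the polynomial $\mathcal O$-algebra on the $T_w$ and $\nu_w$. For a finite set $\Sigma$ of good places with distinct residue characteristics, $\mathbb T_\Sigma$ is the subalgebra generated by those with $w\in\Sigma$.

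### 1.2. Tame parameters and Whittaker vectors

Let $F_v$ be a local field with residue field $\mathbb F_q$ of characteristic $p\ne l$. Let $K_1\subset GL_d(\mathcal O_v)$ be the first congruence subgroup and $\mathcal H=\mathcal O[K_1\backslash G_v/K_1]$. Let $N$ be the upper unipotent subgroup, and $\psi$ the generic character of $N$ defined by an additive character of conductor $\varpi_v$. It defines an idempotent $e_v\in\mathcal O[N(\mathbb F_q)]\subset\mathcal H$. Write $\mathrm{Wh}$ for $(N,\psi)$-coinvariants.

Let $P$ be the ring of functions of $(\phi,\sigma)\in GL_d\times GL_d$ over $\mathcal O$. Put $R=P/(f_1,\dots,f_{d^2})$, where the $f_i$ are the entries of $\phi\sigma\phi^{-1}-\sigma^q$. We use the following facts [He1, He2, HM, DHKM].

- For a smooth representation $\pi$ with depth zero direct factor $\pi_0$, there is a functorial isomorphism $e_v\pi\simeq\mathrm{Wh}(\pi_0)$. The ring $Z=e_v\mathcal He_v$ is identified with the centre of $\mathcal H$, and $\mathcal H$ is finite over it.
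- The ring $R$ is a reduced, $\mathcal O$-flat complete intersection of relative dimension $d^2$. The geometric components of $R[1/l]$ are the closures of the loci where $\sigma$ has a given conjugacy class.
- A point $\rho$ of $R[1/l]$ is smooth if and only if $\mathrm{Hom}(\rho,\rho(1))=0$, that is, if and only if the corresponding irreducible representation of $G_v$ is generic.
- There is a homomorphism $Z\to R$ interpolating the local Langlands correspondence.

*Remark.* The data $(\mathcal H,e_v,Z\to R)$ depend only on the residue field. For $\mathcal H$ this follows from its presentation in [Ch], by $GL_d(\mathbb F_q)$ and diagonal matrices of powers of $\varpi_v$. Jacquet modules are computed by these generators acting on the invariants of the finite unipotent radicals, so supercuspidal supports match. Finally, the parameter of a depth zero supercuspidal representation is determined by its Green parameter and its central character [BH]. So the facts above also hold in characteristic $p$.

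**Definition 1.2.1.** Multiplication in $\mathcal H$ gives an $R$-valued pairing between $R\otimes_Ze_v\mathcal H$ and $\mathcal He_v\otimes_ZR$. Let $\mathcal P'$ and $\mathcal P$ be their quotients by the kernels of this pairing.

A *generic lattice* is an $R\otimes_Z\mathcal H$-module $M$, finite free over $\mathcal O$, with the following property: $M\otimes\overline L$ is a direct sum of modules $\pi^{K_1}$, with $R$ acting on each through a smooth point corresponding to $\pi$.

The Gelfand–Kazhdan anti-involution, transposition in the antidiagonal, fixes $e_v$ and every element of $Z$. Hence $\mathcal P\simeq\mathcal P'$ as $R$-modules.

**Lemma 1.2.2.** *For a generic lattice $M$, the action of $\mathcal H$ induces maps*
$$\mathcal P\otimes_Re_vM\longrightarrow M\hookrightarrow\mathrm{Hom}_R(\mathcal P',e_vM),$$
*which become bijective after inverting $l$.*

*Proof.* By genericity, no nonzero element of $M$ is killed by $e_v\mathcal H$, and $\mathcal He_vM$ has finite index in $M$. So both kernels of the pairing act by zero. This gives the maps and the injectivity.

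At a point of $R[1/l]$ the rank of the pairing is $\dim\pi^{K_1}$, for the generic irreducible $\pi$ with the given supercuspidal support. On the smooth locus this depends only on the conjugacy class of $\sigma$, which is locally constant there. So $\mathcal P$ and $\mathcal P'$ are locally free of that rank on the smooth locus, and the last assertion follows. ∎

### 1.3. Self-duality of the family

**Proposition 1.3.1.** *At every closed point $\bar x$ of $\operatorname{Spec}R/\lambda$, the map $\mathcal P\to\mathrm{Hom}_R(\mathcal P',R)$ is bijective, and $\mathcal P$, $\mathcal P'$ are maximal Cohen–Macaulay.*

*Proof.* The statement does not depend on the normalization of the correspondence, so we use the unitary one. The locus where it fails is closed and stable under conjugation, so we may assume $\bar x$ semisimple. It is then monomial. Thus it takes values in $\Gamma=\mu_m\wr\mathfrak S_d\subset GL_d(\mathcal O)$ for some $m>1$ prime to $l$. This group is absolutely irreducible modulo $\lambda$.

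*Step 1: globalization.* Choose an even power $q'\equiv1\bmod l$ of $q$. By Zsigmondy's theorem, $q'^d-1$ has a primitive prime divisor. A character of $\mathbb F_{q'^d}^\times$ of that order gives a tame monomial parameter for the residue field $\mathbb F_{q'}$ which is irreducible modulo $\lambda$. Enlarge $m$ so that it takes values in $\Gamma$.

By [MB], finitely many local $\Gamma$-algebras over a global field are realized by a Galois extension with group $\Gamma$ of a finite extension split at the given places. We obtain a function field $\mathbb K/\mathbb F_q$ and a surjection $\rho_0:G_{\mathbb K}\to\Gamma$ which equals $\bar x$ at a place $v$ of degree one, equals the preceding parameter at a place $v'$, and is trivial at a further place of degree one. The last condition makes $\rho_0$ geometrically surjective.

By Krasner's lemma we may make a further base change, split at these places and at enough others to preserve the image, which kills all other ramification. Let $U$ be the complement of $\{v,v'\}$ in the resulting curve, and fix an idele $a$ of degree one. Let $A_0$ be the ring of deformations of $\overline\rho_0$ on $\pi_1(U)$ whose determinant at $a$ equals $\det\rho_0(a)$.

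*Step 2: cusp forms.* Consider the $\mathcal O$-valued automorphic functions on $GL_d(\mathbb A_{\mathbb K})$, of level $K_1$ at $v,v'$ and spherical elsewhere, on which $a$ acts by $\det\rho_0(a)$. Apply $e_{v'}$ and the block idempotent of $\mathcal O[GL_d(\mathbb F_{q'})]$ attached to $\overline\rho_0$. This block is supercuspidal, so the resulting direct summand consists of cusp forms and has finite rank.

Let $M_0$ be its localization at $\overline\rho_0$, let $\mathbb T_0$ be its unramified Hecke algebra, and put $W_0=e_vM_0$. By [La] and [Ca], $\mathbb T_0$ is a quotient of $A_0$ having $\rho_0$ as a point, and $M_0$ is a generic lattice. The centres $Z$ at $v$ and $v'$ act through $\mathbb T_0$.

Define $M_0^\vee$ and $W_0^\vee$ in the same way from $\rho_0^\vee$ and $\psi^{-1}$. Give the level subgroup volume one. All stabilizers are $p$-groups, so integration is a perfect pairing between $M_0$ and $M_0^\vee$.

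Choose a global additive character inducing the given ones on the residue fields at $v,v'$. The Fourier–Whittaker expansion of cusp forms is valid over $k$. So no nonzero element of $M_0/\lambda$ is killed by $e_v\mathcal H$. The same statement for $M_0^\vee$ gives, by duality, $M_0=\mathcal HW_0$. With Lemma 1.2.2 we find that
$$\mathcal P\otimes_RW_0\longrightarrow M_0=\mathrm{Hom}_R(\mathcal P',W_0)\quad\text{is surjective.}\tag{1.3.2}$$

The Whittaker function of an eigenvector in $W_0/\lambda$ is determined by its first coefficient. This follows from Shintani's recursion on $U$, and from $\mathrm{Wh}(\pi_0)\simeq e_v\pi$ and $e_v\mathcal He_v=Z$ at $v$, likewise at $v'$. So the $\mathcal O$-duals of $W_0$ and $W_0^\vee$ are cyclic over $\mathbb T_0$. They are also faithful, whence $W_0\simeq W_0^\vee\simeq\mathbb T_0$. In particular the congruence ideal of $\mathbb T_0$ at $\rho_0$ is generated by $\langle f,f^\vee\rangle$, where $f,f^\vee$ are the eigenforms with first coefficient $1$.

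*Step 3: $A_0=\mathbb T_0$.* Let $\varphi$ be the characteristic function of the integral adelic row vectors congruent to $(0,\dots,0,1)$ at $v$ and $v'$. Put
$$\mathcal E(g,s)=\sum_{j\in\mathbb Z}\ \sum_{z\in\mathbb K^d\setminus0}\varphi(za^jg)\,|\det a^jg|^s .$$
By Poisson summation, $(1-q^{1-s})\mathcal E(g,s)$ tends at $s=1$ to a power of $p$ divided by $d$. The integral of $ff^\vee\mathcal E$ unfolds to the product of the local Rankin–Selberg integrals.

The local integrals at $v,v'$ are powers of $p$. Indeed, $\varphi$ restricts the integration to the mirabolic subgroup times $K_1$. On this set a Whittaker function fixed by $e_v$ is supported in $NK_1$: comparing its left and right equivariance under column $i+1$ of $N$ shows that it vanishes at $g\in GL_i$ unless the last row of $g$ is congruent to $(0,\dots,0,1)$, and one concludes by descending induction on $i$.

Writing $\sim$ for equality up to a unit of $\mathcal O$, Grothendieck's trace formula and Poincaré duality now give
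$$\langle f,f^\vee\rangle\sim d\,\lim_{s\to1}(1-q^{1-s})L_U(s,\mathrm{ad}\,\rho_0)\sim d\,\det\bigl(1-\mathrm{Frob}\mid H^1(U_{\overline{\mathbb F}_q},\mathrm{ad}\,\rho_0\otimes L)\bigr).\tag{1.3.3}$$

The cotangent module of $A_0$ at $\rho_0$ is dual to the kernel of the map $H^1(U,\mathrm{ad}\,\rho_0\otimes L/\mathcal O)\to L/\mathcal O$ which evaluates the trace at $a$. Geometric irreducibility gives an exact sequence
$$0\to L/\mathcal O\to H^1(U,\mathrm{ad}\,\rho_0\otimes L/\mathcal O)\to H^1(U_{\overline{\mathbb F}_q},\mathrm{ad}\,\rho_0\otimes L/\mathcal O)^{\mathrm{Frob}}\to0 .$$
On the first term, evaluation at $a$ is multiplication by $\pm d$. The geometric $H^1$ is divisible because $U$ is affine. So the length of the cotangent module is the valuation of (1.3.3). The numerical criterion of Wiles and Lenstra [dSRS, Criterion I] gives $A_0=\mathbb T_0$.

*Step 4: conclusion.* Deformations framed at $v$, relative to $\widehat R_{\bar x}$, are governed by the fibre of $R\Gamma(U,\mathrm{ad}\,\overline\rho_0)\to R\Gamma(\mathbb K_v,\mathrm{ad}\,\overline\rho_0)$. This complex has Euler characteristic zero and no $H^0$. It has no $H^3$ because $v'\notin U$. So $h^1=h^2=g$ for some $g$. Adding one equation for the determinant and $d^2-1$ to remove the framing, we get
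$$A_0=\widehat R_{\bar x}[[x_1,\dots,x_g]]/(y_1,\dots,y_{g+d^2}).$$
Since $A_0$ is finite flat over $\mathcal O$, the $y_i$ followed by $\lambda$ form a system of parameters, hence a regular sequence.

Let $R_j$ be the quotient by $y_1,\dots,y_j$. Suppose that $\mathcal P\otimes R_{j+1}\to\mathrm{Hom}_R(\mathcal P',R_{j+1})$ is onto, as it is for the last ring by (1.3.2). Then the injection
$$\mathrm{Hom}_R(\mathcal P',R_j)/y_{j+1}\hookrightarrow\mathrm{Hom}_R(\mathcal P',R_{j+1})$$
is bijective, and Nakayama's lemma gives the same surjectivity for $R_j$. Descending to $j=0$, the injective map $\mathcal P\to\mathrm{Hom}_R(\mathcal P',R)$ is onto at $\bar x$. The bijections also show that our system of parameters is regular on $\mathcal P\otimes R_0$. So $\mathcal P\simeq\mathcal P'$ is maximal Cohen–Macaulay. ∎

## 2. Cohomology of KHT Shimura varieties

### 2.1. Localization at a non-Eisenstein ideal

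From now on $\mathfrak m$ is a maximal ideal of $\mathbb T$ such that $T_w\equiv\mathrm{tr}\,\overline\rho(\mathrm{Frob}_w)$ for an absolutely irreducible $\overline\rho:G_F\to GL_d(k)$. Let $\mathcal L$ be the $\mathcal O$-local system given by a lattice in an irreducible algebraic representation $\xi$.

Let $\Pi$ be a $\xi$-cohomological automorphic representation of $G$ or $\overline G$ lifting $\mathfrak m$. Its base change to $GL_d$ is cuspidal, because $\overline\rho$ is irreducible. The following is known by [Ko], [HT, Ch. VI–VII] and [TY]; for $\overline G$ see also [CHT, §3.3].

- There is a lift $\rho_\Pi$ of $\overline\rho$ with $\mathrm{tr}\,\rho_\Pi(\mathrm{Frob}_w)=T_w$. It satisfies $\rho_\Pi\simeq\rho_\Pi^{c,\vee}\otimes\nu$, where $\nu(\mathrm{Frob}_w)=\nu_w$. It is Hodge–Tate, with weights prescribed by $\xi$.
- At a split place $v$ where the group is $GL_d$, the representation $\Pi_v$ is generic and essentially tempered. Its parameter, in a fixed normalization, is $\rho_\Pi|_{G_{F_v}}$, which is pure.
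- We have $H^{d-1}(X_{\overline F},\mathcal L)_{\mathfrak m}\otimes\overline L=\bigoplus\Pi^\infty\otimes V_\Pi$, where every constituent of $V_\Pi$ is isomorphic to $\rho_\Pi$.

We choose $\xi$ so that, at one embedding, any two disjoint nonempty sets of Hodge–Tate weights have different averages. Any highest weight with rapidly increasing gaps will do.

**Lemma 2.1.1.** *The representation $V_\Pi$ is semisimple.*

*Proof.* By Sen's theorem, the Zariski closure of the image of $\rho_\Pi$ contains the Hodge–Tate cocharacter $\mu$. Every component of the closure contains an element $g$ normalizing a maximal torus through $\mu$. Such a $g$ permutes the eigenlines of $\mu$, and the condition on averages makes $g\mu(s)$ regular semisimple for general $s$. So regular semisimple elements are dense.

By the Eichler–Shimura relation [DHKZ] and Chebotarev's theorem, each $g\in G_F$ acting on $V_\Pi$ is killed by the characteristic polynomial of $\rho_\Pi(g)$. View a self-extension of $\rho_\Pi$ occurring in $V_\Pi$ as a deformation over $\overline L[\epsilon]$. Its trace is constant in $\epsilon$ wherever $\rho_\Pi(g)$ is regular semisimple, hence everywhere. It is therefore split [Ca]. ∎

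### 2.2. Freeness of the Whittaker part

Let $\mathcal V$ be a nonempty finite set of split places, other than $v_0,v_0^c$, with distinct residue characteristics. If one of them lies over $p_0$, we require it to lie over $v_0|_E$. Take a level which is $K_1$ at each $v\in\mathcal V$, and put $e=\prod_{v\in\mathcal V}e_v$.

**Proposition 2.2.1.** *(i) For every $\mathcal L$ and $i\ne d-1$, we have $eH^i(X_{K,\overline F},\mathcal L/\lambda)=0$.*

*(ii) For $v\in\mathcal V$, the pullback $e_vR\Gamma(X_{\overline F},\mathcal L/\lambda^n)\to e_vR\Gamma(\mathcal X,\mathcal L/\lambda^n)$ has a retraction $r_v$, equivariant for the Hecke action away from $v$ and compatible in $n$. Conjugation by $G_{F_v}$ changes $r_v$ only by the action of scalars on $\mathcal X$.*

*Proof.* At infinite level at $v$, over $\mathbb C_p$, the Hodge–Tate filtration is a line $\mathrm{Lie}\,\mathcal G(1)\subset\mathbb C_p^d$. It defines the period map $\pi_{HT}$ to $\mathbb P^{d-1}$, which is $G_v$-equivariant and $G^v$-invariant. Let $\mathcal U$ be the preimage of the affine space $z_d\ne0$. The vector with $z_d=1$ gives an $N\times G^v$-invariant section of $\mathcal X$ over $\mathcal U$. The group $G_{F_v}$ multiplies this section by a scalar.

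We claim that $\mathrm{Wh}$ kills the cohomology of the complement of $\mathcal U$. The Newton strata of $\mathbb P^{d-1}$ are $G_v\times^{P_V}\Omega_V$. Here $V\subset F_v^d$ is a subspace, $P_V$ is its stabilizer, and $\Omega_V\subset\mathbb P(V)$ is Drinfeld's space. The sheaves $R^j\pi_{HT*}(\mathcal L/\lambda^n)$ are pulled back from $\mathrm{Bun}_G$ [DHKZ]. The unipotent radical of $P_V$ fixes $\Omega_V$ and acts on the corresponding bundle through the unipotent part of its automorphism group. So it acts trivially on these sheaves over $\Omega_V$ [FS, V.2].

Each stratum therefore contributes parabolically induced representations. Its intersection with the hyperplane $z_d=0$ contributes their sections over $\{V\subset\ker z_d\}$. This set misses the open $N$-orbit of the Grassmannian, and only that orbit contributes to $\mathrm{Wh}$. The claim follows.

Thus, after applying $\mathrm{Wh}$, the cohomology of $X$ and of $\mathcal X$ equals the compactly supported cohomology over $\mathcal U$. Restriction to the section gives a retraction. Passing to the depth zero direct factor gives (ii).

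Every ball in the affine space is carried by $G_v$ into an arbitrarily small ball around a rational point. So its preimage comes from a smooth affinoid at a deep enough finite level [Sc1, Theorem IV.1.1]. By Artin vanishing [Ha] and duality, the compactly supported cohomology of this affinoid vanishes in degrees below $d-1$. The same then holds for $\mathcal U$, which proves (i) for $i<d-1$. Poincaré duality, applied with $\psi^{-1}$ and $\mathcal L^\vee$, gives the other degrees. ∎

Fix the level away from $v_0$ and put
$$H=\varinjlim_{K_{v_0}}eH^{d-1}(X_{K,\overline F},\mathcal L)_{\mathfrak m}.$$
This is an admissible, torsion free $\mathcal O[G_{v_0}]$-module. Its depth is bounded in terms of $\overline\rho$, so it is finitely generated. The image $A$ of $\mathbb T$ in $\mathrm{End}(H)$ is reduced, local and finite flat over $\mathcal O$. By [Ca] there is $\rho:G_F\to GL_d(A)$ with $\rho\simeq\rho^{c,\vee}\otimes\nu$. By Lemma 2.1.1, $A[G_F]$ acts on $H$ through $M_d(A)$. Hence, as in [Sc2, §5],
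$$H=\rho\otimes_AH_0 .$$
By Chebotarev's theorem, omitting finitely many generators of $\mathbb T$ changes neither $H$ nor $A$.

### 2.3. The Flach cocycle

Take $\Sigma$ such that $\mathbb T_\Sigma\to A$ is onto. In this subsection, $\mathrm{End}$ and $\mathrm{Ext}$ refer to smooth $\mathbb T_\Sigma[G_{v_0}]$-modules. The cohomology of an equivariant sheaf on the tower defines a complex of such modules, by taking invariants in an injective resolution. Geometric constructions are made modulo $\lambda^n$, compatibly in $n$. Since $H$ has a resolution by finitely generated projectives, its Ext groups modulo $\lambda^n$ are finite, and their limit is the Ext group over $\mathcal O$.

For a variable $T$ of $\mathbb T_\Sigma$, let $\partial_T$ be the self-extension of a module in which $T$ acts as $T+\epsilon$. If $t\in\mathbb T_\Sigma$ kills both ends of an extension $\theta$, write $\theta(t)$ for the map from the quotient to the submodule induced by $t$.

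Put $\mathcal C=eR\Gamma(\mathcal X,\mathcal L)_{\mathfrak m}[d-1]$. There is a Gysin triangle
$$H\longrightarrow\mathcal C\longrightarrow H(-1)[-1].$$
Scalars act trivially on $\mathcal C/\lambda^n$ in the derived category, because they form a divisible group and the automorphism group is finite. So $G_F$ acts continuously on the retractions $\mathcal C\to H$. By Proposition 2.2.1 these form a torsor under $\mathrm{Ext}^1(H,H)(1)$. Let
$$\kappa\in H^1\bigl(F,\ \mathrm{ad}\,\rho\otimes_A\mathrm{Ext}^1(H_0,H_0)(1)\bigr)$$
be its class. It is trivial at each $v\in\mathcal V$, since $r_v$ is fixed by $G_{F_v}$. By good reduction of $X$ and $\mathcal X$, it is unramified outside $S$ and the primes below $\Sigma$.

**Proposition 2.3.1.** *Let $w\in\Sigma$ lie over $u$ and $p$, and let $x\mid p$. On inertia at $x$, the class $\kappa$ is the tame character times $\pm(h_x\partial_{T_w}+\nu_w\partial_{\nu_w})$, with a universal sign, where*
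$$h_x=\begin{cases}\rho(\mathrm{Frob}_w)&x=w,\\ 0&x\mid u,\ x\ne w,\\ T_w-\nu_w\,\rho(\mathrm{Frob}_{w^c})^{-1}&x=w^c,\\ T_w&x\mid u^c,\ x\ne w^c.\end{cases}$$

*Proof.* After forgetting $T_w$ and $\nu_w$, the smooth proper model trivializes the action of the inertia group $I_x$ on $\mathcal C$. An $I_x$-equivariant endomorphism of $\mathcal C$ then has a residue in
$$H^1\bigl(I_x,\mathrm{Hom}(\mathcal C,\mathcal C[-1])\bigr)\subset\mathrm{End}_{\mathcal O}(H).$$
An element of $I_x$ acts as the identity of $\mathcal C$, together with the self-homotopies of $T_w$ and $\nu_w$ given by their residues. So these residues are the coefficients of $\partial_{T_w}$ and $\partial_{\nu_w}$.

Let $Y$ be the flat closure of the correspondence $T_w$ in the moduli space of isogenies. It is finite over $X$. Let $\mathcal K$ be the direct image of $\mathcal L$ from $\mathcal X$, a lisse complex on $X$. The operator $T_w$ is the proper direct image of the Borel–Moore class on the generic fibre of $Y$ given by the isomorphism $p_2^*\mathcal K\simeq p_1^*\mathcal K$.

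Residues commute with proper direct images. The residue of this class has top degree on the special fibre of $Y$, so it is determined at the generic points. There the isogeny acts on $\mathrm{Lie}\,\mathcal G$ by a function $a$. The isomorphism is the identity plus or minus the Kummer class of $a$, whose residue is $\mathrm{ord}(a)$. So $h_x$ is the action of the cycle $\mathrm{div}(a)$.

For $x=w$, all generic points are ordinary. The function $a$ is a unit where $C$ is étale. Where $C=\mu_p$, the scheme $Y$ is locally isomorphic to $X$ and $a$ is $p$ times a unit. So $\mathrm{div}(a)$ is the graph of Frobenius. For the other $x\mid u$, the function $a$ is a unit.

For $x\mid u^c$, the isogeny complementary to ours in multiplication by $p$ is of type $T_{w^c}$. So $\mathrm{div}(a)$ is the whole special fibre, which acts as $T_w$, minus the divisor just computed for $w^c$. The latter is zero unless $x=w^c$. In that case it is the transposed graph of Frobenius translated by $\langle p\rangle$, and it acts as $p^{d-1}\langle p\rangle\mathrm{Frob}_{w^c}^{-1}$.

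Finally, for $\nu_w$ we have $a=p$ at every $x$. ∎

**Proposition 2.3.2.** *Let $y$ be a good place over $p$, and let $\mathbb T^p\subset\mathbb T$ be generated by the operators prime to $p$. The map $\mathbb T^p\to A$ factors through a finite local quotient $A_y$ with the following properties.*

*(i) The $T_w\in A_y$ are the Frobenius traces of a deformation of $\overline\rho$.*

*(ii) If $\Sigma$ is prime to $p$ and $t\in\mathbb T_\Sigma$ vanishes in $A_y$, then $\kappa(t)\in H^1(F,\mathrm{End}(H)(1))$ is trivial at $y$.*

*Proof.* On the geometric special fibre at $y$, the Hasse invariant is a section of the ample bundle $(\mathrm{Lie}\,\mathcal G)^{1-p}$. It vanishes simply on a smooth divisor $D$, whose complement $U$ is affine. By Proposition 2.2.1, weak Lefschetz and duality on $D$, the groups $eH^i(D,\mathcal L/\lambda)$ vanish for $i\ne d-2$. So $eR\Gamma_c(U,\mathcal L/\lambda)$ is concentrated in degree $d-1$, where it surjects onto the cohomology of $X$.

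Let $l^a$ be the $l$-part of $p-1$, and let $U'\to U$ be the cyclic cover extracting an $l^a$-th root of the Hasse invariant. Its group is an $l$-group. So the direct image of $\mathcal L/\lambda$ and the kernel of its trace map are iterated extensions of $\mathcal L/\lambda$. It follows that $H'=\varinjlim eH_c^{d-1}(U',\mathcal L)_{\mathfrak m}$ is torsion free, that the other degrees vanish, and that the trace gives a surjection $\tau:H'\to H$.

The cover has a smooth compactification $\overline U'$ with boundary $D$. So Frobenius weights split $H'[1/l]$ into the localizations of $eH^{d-1}(\overline U')$ and $eH^{d-2}(D)$. These are cohomology groups of Harris–Taylor perverse sheaves. All $\Pi$ lifting $\mathfrak m$ are essentially tempered at $y$, so the localized rational cohomology of such sheaves is concentrated in degree zero [Bo2, §3]. The nearby cycles spectral sequence therefore degenerates. Hence both pieces are Hecke subquotients of the cohomology of the generic fibre at a deeper level at $y$. The image $A_y$ of $\mathbb T^p$ in $\mathrm{End}(H')$ thus satisfies (i), by [Ca].

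On $U'$, a power of $\mathrm{Lie}\,\mathcal G$ prime to $l$ is trivialized, compatibly with Hecke operators and Frobenius. So the Gysin triangle of $U'$ has a Frobenius invariant retraction $r'$. Let $r$ be a retraction for $X$, and represent $\kappa$ by $g\mapsto g(r)-r$. The class $\theta=r\tau-\tau r'\in\mathrm{Ext}^1(H',H)(1)$ satisfies
$$(\mathrm{Frob}_y-1)\,\theta(t)=\kappa(\mathrm{Frob}_y)(t)\circ\tau .$$
Thus $\theta(t):H'\to H(1)$ commutes with Frobenius on $\ker\tau$. The weights of $H'$ are that of $H$ and one less, whereas the weight of $H(1)$ is two less. So $\theta(t)$ kills $\ker\tau$ and has the form $b\circ\tau$. Then $\kappa(\mathrm{Frob}_y)(t)=(\mathrm{Frob}_y-1)b$, which is (ii). ∎

### 2.4. From the cohomology to the definite group

Choose a level for $\overline G$ which agrees with the previous one away from $v_0$. Let $W$ be the image of $e$ on the $\mathfrak m$-localized automorphic forms on $\overline G$ of that level with coefficients $\mathcal L$. It is finite free over $\mathcal O$.

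**Proposition 2.4.1.** *The algebra $\mathbb T$ acts on $W$ through $A$. There are $A$-linear maps*
$$\mathrm{End}(H_0)\to\mathrm{End}_A(W),\qquad\mathrm{Ext}^1(H_0,H_0)\to\mathrm{Ext}^1_{\mathbb T_\Sigma}(W,W)$$
*which preserve the classes $\partial_T$ and commute with $\theta\mapsto\theta(t)$ for $t\in\ker(\mathbb T_\Sigma\to A)$.*

*Proof.* At $v_0$, the Igusa stack gives a sheaf $\mathcal F$ on $\mathrm{Bun}_{GL_d}$, equivariant away from $v_0$, such that $i_1^*T_\mu\mathcal F$ is $R\Gamma(X)[d-1]$ up to a Tate twist [DHKZ]. Here $T_\mu$ is the minuscule Hecke functor of rank $d$ and $i_1$ is the stratum of the trivial bundle. At the basic point $b$, of slope $\pm1/d$, the stalk $i_b^*\mathcal F$ is the cohomology of the supersingular Igusa variety. By supersingular uniformization (see [Bo1, §2.3]), it is a sum of copies of the space of automorphic forms on $\overline G$.

Let $T_\mu^\vee$ be the dual Hecke functor. Every degree zero modification of length one of $\mathcal O(\pm1/d)$ is semistable, hence trivial. So $i_b^*T_\mu^\vee$ factors through $i_1^*$. After taking derived invariants under the level at $v_0$, the resulting functor is
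$$\Phi=R\mathrm{Hom}_{G_{v_0}}(\mathcal M,-).$$
Here $\mathcal M$ is, up to shift and twist, the compactly supported cohomology of the Drinfeld tower at that level. It is a compact object [FS, IX.3].

The unit and counit $\mathcal F\to T_\mu^\vee T_\mu\mathcal F\to\mathcal F$ compose to $\pm d$ [FS, IX.2]. They give morphisms
$$W\xrightarrow{\ \alpha\ }\Phi(H)\xrightarrow{\ \beta\ }W,\qquad\beta\alpha=d,$$
in the derived category of $\mathbb T$-modules, after adjusting a sign. Since $W$ is torsion free, $\mathbb T$ acts on it through $A$.

By [Da], for irreducible $\pi$ in characteristic zero, $\Phi(\pi)$ vanishes unless $\pi$ is elliptic, and it is concentrated in the middle degree if $\pi$ is a discrete series. A generic elliptic representation is a discrete series. So $\Phi(H)[1/l]$ is concentrated in degree zero. Moreover, at each point of the support of $W[1/l]$, the restriction of $\rho$ to the Weil group at $v_0$ has only scalar endomorphisms.

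Consider the $A$-linear map $M_d(A)\to\mathrm{End}_A(W)$ given by $\gamma\mapsto\beta\Phi(\gamma)\alpha$. Two copies of the Weil group act on $T_\mu^\vee T_\mu\mathcal F$, and $\alpha,\beta$ are invariant under the diagonal. One copy acts through $H$, up to a scalar. The other acts by automorphisms of the functor $\Phi$, and so commutes with $\Phi(\gamma)$. Our map is therefore invariant under conjugation by the Weil group. By the previous paragraph it is a multiple of the trace after inverting $l$. Taking $\gamma=1$ gives
$$\beta\Phi(\gamma)\alpha=\mathrm{tr}\,\gamma .$$

Now take $\gamma$ to be an idempotent of rank one. We obtain maps $\alpha_0:W\to\Phi(H_0)$ and $\beta_0:\Phi(H_0)\to W$ with $\beta_0\alpha_0=1$, even if $l\mid d$. The required maps are $\theta\mapsto\beta_0\Phi(\theta)\alpha_0$. They preserve $\partial_T$ by naturality. Compatibility with $\theta\mapsto\theta(t)$ can be checked after inverting $l$. It holds there because $\Phi(H_0)$ is a module and $\alpha_0,\beta_0$ are module maps. ∎

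From now on $\kappa$ denotes the image of the Flach class in
$$H^1\bigl(F,\mathrm{ad}\,\rho\otimes_A\mathrm{Ext}^1_{\mathbb T_\Sigma}(W,W)(1)\bigr).$$
It has all the local properties established in §2.3.

## 3. Non-degeneracy of automorphic forms

### 3.1. Finite projective dimension

Suppose that $\mathcal V=\{v,v'\}$, or that $\mathcal V=\{v\}$ and $\overline\rho\not\simeq\overline\rho(1)$. Assume that $\overline\rho$ is tame at $v$. We now write $R$ for the local ring, at the point given by $\overline\rho$, of the ring of §1.2. A basis of $\rho$ gives a homomorphism $R\to A$.

**Lemma 3.1.1.** *Let $\eta_v\in H^1(F_v,\mathrm{ad}\,\rho\otimes L/\mathcal O)$. There are a finite set $Q$ of good places and a class $\eta\in H^1(G_{F,S\cup Q},\mathrm{ad}\,\rho\otimes L/\mathcal O)$ which restricts to $\eta_v$ at $v$, is zero at $S\setminus\mathcal V$, and is locally divisible by $l$ at every $y\in Q$.*

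*Proof.* Put $\mathsf T=\mathrm{Hom}_{\mathcal O}(\mathrm{ad}\,\rho,\mathcal O)(1)$. By Poitou–Tate duality, it suffices to find $Q$ such that $\eta_v$ is orthogonal to
$$Y_Q=\{z\in H^1(G_{F,S\cup Q},\mathsf T):\ z_{v'}=0,\ lz_y=0\text{ for all }y\in Q\}.$$
The condition at $v'$ is omitted if $\mathcal V=\{v\}$. A torsion local class at $y$ is unramified. So the $Y_Q$ form a decreasing family in the compact module $H^1(G_{F,S},\mathsf T)$. As $\eta_v$ has finite order, it is enough to prove that $\bigcap_QY_Q=0$.

Let $z$ lie in the intersection. By Chebotarev's theorem, $lz(g)\in(g-1)\mathsf T$ for all $g$. So $lz$ is inflated from the image $\Gamma$ of $G_F$ in $GL(\mathsf T)$. The representation $\mathsf T[1/l]$ is semisimple and pure of weight $-2$. Hence $\mathrm{Lie}\,\Gamma$ is reductive and acts semisimply without invariants, and its $H^1$ vanishes. By Lazard's comparison theorem, $H^1(\Gamma,\mathsf T[1/l])=0$.

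So $z$ is torsion and comes from $H^0(F,\mathsf T\otimes L/\mathcal O)$. This group is zero if $\overline\rho\not\simeq\overline\rho(1)$. In general it injects into $H^1(F_{v'},\mathsf T)$, because $H^0(F_{v'},\mathsf T[1/l])=0$ by purity. In both cases $z=0$. ∎

**Theorem 3.1.2.** *The $R$-module $W$ has finite projective dimension.*

*Proof.* Let $\chi_1,\dots,\chi_{d^2}\in\mathrm{Ext}^2_R(W,W)$ be the Eisenbud operators. They are defined by lifting a free resolution of $W$ to $P$ and writing $\tilde d^{\,2}=\sum f_i\chi_i$. By [Gu, Ei], $\mathrm{Ext}_R^*(W,k)$ is finitely generated over $k[\chi_1,\dots,\chi_{d^2}]$. So it suffices to show that every $\chi_i$ is divisible by $l$.

*Step 1: a local derivation.* The points of $A[1/l]$ map to smooth points of $R[1/l]$. So there is a derivation $\tilde\delta:P\to A[1/l]$ with $\tilde\delta f_i=1$ and $\tilde\delta f_j=0$ for $j\ne i$. It induces a derivation $\delta_v:R\to A\otimes L/\mathcal O$, and hence a class
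$$[\delta_v]\in\mathrm{Ext}^1_R(W,W\otimes L/\mathcal O).$$
Applying $\tilde\delta$ to the formula for $\tilde d^{\,2}$ shows that the boundary of $[\delta_v]$ in $\mathrm{Ext}^2_R(W,W)$ is $\pm\chi_i$.

The derivation $\delta_v$ is a first order deformation of $\rho|_{G_{F_v}}$, with some class $\eta_v$. Derivations coming from coboundaries lift to derivations $R\to A[1/l]$, so the boundary of $[\delta_v]$ depends only on $\eta_v$.

*Step 2: a global deformation.* Choose $Q$ and $\eta$ as in Lemma 3.1.1, and write $\eta_y=l\eta'_y$ for $y\in Q$. Represent $\eta$ by a cocycle with coefficients in a finite submodule $J\subset A\otimes L/\mathcal O$. It defines a deformation $\rho_\eta=(1+\epsilon\eta)\rho$ over $A\oplus\epsilon J$.

Let $\vartheta$ be the restriction to $G_F$ of $(\mathrm{cor}_{F/E}\,\mathrm{tr}\,\eta)^c$. For good $w$ over $u$, prime to $Q$, we have
$$\vartheta(\mathrm{Frob}_w)=\sum_{x\mid u^c}\mathrm{tr}\,\eta(\mathrm{Frob}_x).$$
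Let $\rho^\sharp$ be the sum of the three first order deformations of $\rho$
$$\rho_\eta,\qquad\rho_\eta^{c,\vee}\otimes\nu,\qquad\rho\otimes(1+\epsilon\vartheta),$$
and put $\nu^\sharp=\nu\,(1+\epsilon\vartheta+\epsilon\vartheta^c)$. The class $\eta$ vanishes at all places above $(v|_E)^c$. So the class of $\rho^\sharp$ at $v$ is $\eta_v$.

Send the operators prime to $Q$ to $A\oplus\epsilon J$ by $T_w\mapsto\mathrm{tr}\,\rho^\sharp(\mathrm{Frob}_w)$ and $\nu_w\mapsto\nu^\sharp(\mathrm{Frob}_w)$. Let $A^\sharp$ be the algebra they generate in
$$(A\oplus\epsilon J)\times\prod_{y\in Q}A_y .$$
It is local and finite over $\mathcal O$. Let $\delta:A^\sharp\to J$ be the coefficient of $\epsilon$. By [Ca] the Galois representations over the factors descend to $A^\sharp$. Lifting the basis of $\rho$ gives a map $R\to A^\sharp$, and $\delta|_R$ has class $\eta_v$. Choose $\Sigma$, prime to $Q$, such that $\mathbb T_\Sigma\to A^\sharp$ is onto.

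*Step 3: reciprocity.* Pair $\kappa$ with $\eta$ by the trace. The reciprocity law gives
$$\sum_x\mathrm{inv}_x(\kappa\cup\eta)=0\quad\text{in }\mathrm{Ext}^1_{\mathbb T_\Sigma}(W,W\otimes L/\mathcal O).$$
At $\mathcal V$ the class $\kappa$ vanishes, and at the rest of $S$ the class $\eta$ vanishes. Only $Q$ and the primes below $\Sigma$ can contribute.

By Proposition 2.3.1, the prime $p$ below $w\in\Sigma$ contributes, up to a universal sign,
$$\sum_{x\mid p}\Bigl(\mathrm{tr}\bigl(h_x\eta(\mathrm{Frob}_x)\bigr)\,\partial_{T_w}+\nu_w\,\mathrm{tr}\,\eta(\mathrm{Frob}_x)\,\partial_{\nu_w}\Bigr).$$
The coefficient of $\partial_{T_w}$ here is
$$\mathrm{tr}(\eta\rho)(\mathrm{Frob}_w)-\nu_w\,\mathrm{tr}(\eta\rho^{-1})(\mathrm{Frob}_{w^c})+T_w\,\vartheta(\mathrm{Frob}_w).$$
Its three terms are the derivatives of the traces of our three deformations, so it equals $\delta(T_w)$. The coefficient of $\partial_{\nu_w}$ is $\delta(\nu_w)$. Summing over $\Sigma$, we obtain
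$$[\delta]=\pm\,l\sum_{y\in Q}\theta_y,\qquad\theta_y=\mathrm{inv}_y(\kappa\cup\eta'_y).\tag{3.1.3}$$

If $t\in\mathbb T_\Sigma$ vanishes in $A^\sharp$, then $\theta_y(t)=\mathrm{inv}_y(\kappa(t)\cup\eta'_y)=0$ by Proposition 2.3.2. So (3.1.3) is an identity between extensions of $A^\sharp$-modules. Restrict it to $R$ and take the boundary. By Step 1, $\chi_i$ is divisible by $l$. ∎

### 3.2. Proof of the main result

It remains to remove the second place $v'$. Let $M$ be the module of $\mathfrak m$-localized forms on $\overline G$ with coefficients $\mathcal L$ and level $K_1$ at $v$, where $\overline\rho$ is tame at $v$. It is a generic lattice by §2.1. We assume that the level at $l$ is torsion free and acts trivially on $\mathcal L/\lambda$. Then $\overline G(\mathbb Q)$ has trivial stabilizers.

**Lemma 3.2.1.** *Fix a generator of the $l$-Sylow subgroup of $\mathbb F_q^\times$. Let $1+s_i\in k[GL_d(\mathbb F_q)]$ be the diagonal matrix with this generator in position $i$ and $1$ elsewhere. If a $k[GL_d(\mathbb F_q)]$-module is killed by the Gelfand–Graev idempotent, then its $N(\mathbb F_q)$-invariants are killed by $\Delta=\prod_{i<j}(s_i-s_j)^{d!}$.*

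*Proof.* Let $e_N$ be the average over $N(\mathbb F_q)$, and $e'$ a Gelfand–Graev idempotent of the opposite unipotent group. Write $e_Ne'e_N=\sum_wb_w$ according to the Bruhat cells. The term $b_1$ is a unit times $e_N$.

For $w\ne1$, choose $i$ with $w^{-1}(i)\ne i$. The operation $b\mapsto s_ib-bs_{w^{-1}(i)}$ preserves the cells, kills $b_w$, and multiplies $b_1$ by $s_i-s_{w^{-1}(i)}$. Performing all these operations shows that $\Delta e_N$ lies in the two-sided ideal generated by $e'$. ∎

**Proposition 3.2.2.** *We have $M=\mathcal He_vM$.*

*Proof.* By Proposition 1.3.1, the module $\mathcal P'$ over the Gorenstein ring $R$ has a complete free resolution $F_\bullet$, and its dual is $\mathcal P$. Put $C^i=\mathrm{Hom}_R(F_i,e_vM)$. The cycles in degree $0$ are $\mathrm{Hom}_R(\mathcal P',e_vM)$, and the boundaries are the image of $\mathcal P\otimes e_vM$. By Lemma 1.2.2, $M$ lies between the two. We must show that $C^{-1}\to M$ is onto. Let
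$$C_+=(M\to C^0\to C^1\to\cdots),$$
with $M$ in degree $-1$.

Put $r=d^2+3$. For each $n$, choose $r$ good places $y$ over distinct primes congruent to $1$ modulo $l^n$. Form the same objects with level $K_1$ at these places. For each $y$, Theorem 3.1.2 with $\mathcal V=\{v,y\}$ shows that $e_ye_vM$ has finite projective dimension. So $e_yC$ is acyclic. Hence so is $e_yC_+$, and so is $e_yC_+/\lambda$.

Pass to the invariants under the groups $N(\mathbb F_{q_y})$ and reduce modulo $\lambda$. Call the resulting objects $M_n$, $C_n$ and $C_{+,n}$. Their terms are free over the group algebra of the $l$-part of the product of the diagonal tori. This algebra is the quotient of
$$\mathsf S=k[[s_{j,i}:1\le j\le r,\ 1\le i\le d]]$$
by an ideal contained in $\mathfrak n^{l^n}$, where $\mathfrak n$ is the maximal ideal.

By Lemma 3.2.1, the cohomology of $C_{+,n}$ is killed by $\Delta_1,\dots,\Delta_r$. These form a regular sequence in $\mathsf S$ which does not depend on $n$. The complex $C_{+,n}$ is bounded below, with terms injective over the group algebra. So each $\Delta_j^{r+4}$ is $\mathsf S$-linearly null-homotopic in degrees at most $r$.

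We patch with a nonprincipal ultrafilter $\mathfrak U$, as in [Sc2], but without any bound on the ranks. For each of our families $(Y_n)$, put
$$Y_\infty=\varprojlim_j\ \prod\nolimits_{\mathfrak U}Y_n/\mathfrak n^j .$$
The ultraproducts are free over $\mathsf S/\mathfrak n^j$, compatibly in $j$. So $Y_\infty$ is flat over $\mathsf S$. The homotopies pass to $C_{+,\infty}$.

Suppose that $C_{+,\infty}$ has its first nonzero cohomology in a degree $i\le r-2$. That group is killed by a power of the ideal $I=(\Delta_1,\dots,\Delta_r)$. So $R\mathrm{Hom}_{\mathsf S}(\mathsf S/I,C_{+,\infty})$ is nonzero in degree $i$. By flatness and the Koszul complex, however, it lies in degrees at least $r-1$. This contradiction shows that $C_{+,\infty}$ is exact in degrees at most $d^2+1$.

Now $C_\infty=\mathrm{Hom}_R(F_\bullet,e_vM_\infty)$ has $d^2+1$ consecutive vanishing cohomology groups. This forces it to be acyclic [AB, Theorem 4.7]. The argument needs no finiteness of $e_vM_\infty$. Indeed, the iterated cone of the $d^2$ Eisenbud operators on $F_\bullet$ is contractible. Each cone shortens a gap in the cohomology by at most one. A complex with acyclic cone has $2$-periodic cohomology, so it is acyclic if it has a gap of length two.

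Therefore $C^{-1}_\infty\to M_\infty$ is onto. Reducing modulo $\mathfrak n$ and applying Nakayama's lemma, $C_n^{-1}\to M_n$ is onto for some $n$. That is, $M_n=\mathcal He_vM_n$. The trace map from $M_n$ to the original $M/\lambda$ is surjective, because stabilizers are trivial. The proposition follows. ∎

*Proof of the theorem.* Let $\pi$ be an irreducible subrepresentation as in the introduction. Put $v=w_0$, replacing it by its conjugate if §2.2 requires this. We may choose the copy of $\pi$ so that $\mathbb T$ and the central factor $\mathbb Q_p^\times$ act on it by characters. After twisting by a Dirichlet character of the multiplier, we may assume that the level contains $\mathbb Z_p^\times$. The action of $G_v$ then differs from the original action by an unramified twist.

The corresponding $\overline\rho$ is a twist of $\overline\rho_{\mathfrak m}$ or of its dual. It is irreducible and tame at $v$. All its lifts are tame at $v$, so $\pi$ has depth zero. Shrinking the level at $l$ is harmless, and makes the forms with coefficients $\mathcal L/\lambda$ a sum of copies of the $k$-valued forms.

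Suppose that $\pi$ is not generic, and take $0\ne f\in\pi^{K_1}$. Then $e_v\mathcal Hf=0$. Summation over the finite double coset space pairs the localization at $\mathfrak m$ perfectly with the localization at the contragredient ideal. Apply Proposition 3.2.2 to that ideal and to $\psi^{-1}$. It shows that $f$ is orthogonal to the whole dual space, so $f=0$, a contradiction. ∎

### 3.3. Level raising

**Proposition 3.3.1.** *In the situation of §3.1, suppose that $W\ne0$. Then every irreducible component of $\operatorname{Spec}R$ contains the parameter of an automorphic representation contributing to $W$.*

*Proof.* The module $W$ has depth one and $\dim R=d^2+1$. By Theorem 3.1.2 and the Auslander–Buchsbaum formula, its projective dimension is $d^2$. For a minimal prime $\mathfrak p$ of $R$, the intersection theorem [Ro] gives
$$d^2+1=\dim R/\mathfrak p\le\mathrm{pd}_RW+\dim(W/\mathfrak pW).$$
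So $W/\mathfrak pW$ is not $l$-torsion, which is the assertion. ∎

To deduce the proposition of the introduction, shrink the level at $l$ and pass to the weight $\xi$. If $\overline\rho\simeq\overline\rho(1)$, take any good place as $v'$. Then $W\ne0$, because the automorphic lifts are generic of depth zero at $\mathcal V$. The lift $\tau$ lies on the component of $\operatorname{Spec}R$ indexed by the conjugacy class of $\tau(\sigma)$. An automorphic point of that component is smooth, so it lies on no other component. It therefore has the same conjugacy class of $\sigma$, and hence the same restriction to inertia. ∎
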